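\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin = 1.2in]{geometry}
\newcommand{\E}{\mathsf{E}}
\newcommand{\var}{\mathsf{Var}}
\newcommand{\cov}{\mathsf{Cov}}
\newcommand{\pr}{\mathsf{P}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\tsp}{\mathsf{T}}
\newcommand{\rN}{\mathcal{N}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diag}{diag}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{assmp}{Assumption}

\begin{document}

\title{Efficient Maximum Likelihood Estimation Using Subsets with Applications to Sparse Crossed Mixed Models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We prove that the global maximum likelihood estimator in a generalized linear mixed model with two crossed random effects is asymptotically normal and efficient, and we find its exact rates of convergence. The responses may be any mixture of Bernoulli, Poisson, and normal, and the predictors are non-stochastic. The numbers of rows and columns may grow at different polynomial rates. The designs range from full tables to tables with a bounded number of observations per row and column. We first give a version of the subset argument that needs neither a compact parameter set nor a Lipschitz condition. We then control the Hessian of the log-likelihood by a maximum principle, without a Laplace approximation.
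\end{abstract}

\section{Introduction}

When random effects are crossed, the log-likelihood of a generalized linear mixed model (GLMM) is neither explicit nor a sum of independent terms. Consistency of the maximum likelihood estimator (MLE) was therefore open until Jiang \cite{Jiang2013} compared the full likelihood with that of a subset of the data. Ekvall and Jones \cite{EJ} weakened the conditions of this subset argument and applied it to a model with predictors and mixed-type responses. Their theorem on global maximizers assumes a compact parameter set and a Lipschitz condition, and their applications give a consistent root of the likelihood equations. They leave rates and limit distributions open. Bellio et al.\ \cite{Bellio} name the rates as one of the main open questions for such models.

Limit distributions are known for linear models with crossed effects \cite{JWG, Lyu, Miller}, for GLMMs with independent clusters \cite{Gao, JWB}, and for a variational composite likelihood estimator \cite{Xu}. The closest earlier work is by Jiang \cite{Jiang2025}, who gave the first proof of asymptotic normality of the MLE in a GLMM with crossed effects, using a second-order Laplace approximation. To our knowledge that analysis concerns a mixed logistic model on a full table, where every random effect is observed many times. We know of no such result for sparse crossed tables or for mixed-type responses. Our main result, Theorem \ref{thm:main}, covers both, allows predictors and very unequal numbers of rows and columns, and concerns the maximizer over the whole parameter set.

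The model is as follows. Observation $i \leq n$ belongs to level $j_k(i)$ of factor $k \leq K$ and has linear predictor
\[
 \eta_i = \eta_i(\theta,\xi) = x_i^\tsp\beta + \sum_{k=1}^K \sigma_k \xi_{k,j_k(i)}, \qquad \theta = (\beta,\sigma)\in\Theta = \R^p\times[0,\infty)^K,
\]
where $\Vert x_i\Vert\leq 1$ and the $\xi_{k,j}$ are independent standard normal. Given $\xi$, the responses $Y_i$ are independent with densities $p_i(y\mid\eta_i) = k_i(y)\exp\{y\eta_i-\psi_i(\eta_i)\}$. Each $\psi_i(t)$ is one of $\log(1+e^t)$, $e^t$, and $t^2/2$, so $Y_i$ is conditionally Bernoulli, Poisson, or normal with unit variance. Different response types can be given separate coefficients by padding the $x_i$ with zeros. The density of $Y$, against a product $\nu$ of counting and Lebesgue measures, is
\begin{equation}\label{eq:dens}
 f_\theta(y) = \E_\xi \prod_{i=1}^n p_i\big(y_i\mid \eta_i(\theta,\xi)\big).
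\end{equation}
The true parameter $\theta^0$ is a fixed interior point of $\Theta$. We put $d = p+K$, $\ell(\theta;y) = \log f_\theta(y)$, and $L_n(\theta) = f_\theta(Y)/f_{\theta^0}(Y)$.

To see why subsets alone cannot give sharp rates, consider an $N\times N$ table. A set of independent responses has at most $N$ elements, yet the coefficient of a predictor that varies from cell to cell should be estimable with error of order $1/N$. We therefore use subsets only to confine the MLE to a ball of polynomially small radius. Inside that ball we show that the log-likelihood is nearly quadratic with a deterministic Hessian. The reason is that a table is a bipartite graph, and the response of the random effects to a change in the parameters or the data solves a heat equation on that graph.

Section \ref{sec:subset} treats subsets for any $K$. Section \ref{sec:appl} gives the limit theory for $K=2$, and Section \ref{sec:disc} says what remains open. The lemmas are proved in the Appendix.

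\section{Global bounds using subsets of the full data}\label{sec:subset}

The design and predictors may change with $n$, and all statements are for large $n$. Positive constants $c, C$ do not depend on $n$ and may change from line to line. Probabilities are under $\theta^0$ unless indicated. A sequence is \emph{negligible} if it is $O(n^{-q})$ for every $q$. Each moment of $Y_i$ is bounded uniformly in $i$ and $n$. Hence each moment of $\Vert Y\Vert_\infty$ is at most $n^{o(1)}$, and $Y$ falls outside $\mathcal Y = \{y:\Vert y\Vert_\infty\leq n\}$ with negligible probability.

Given $\xi$, the model is a $d$-parameter generalized linear model. The following lemma exploits this and replaces the Lipschitz condition of \cite{EJ}. The integral on its left side is a Shtarkov integral \cite{Shtarkov}, and the proof counts cells of a hyperplane arrangement, as in Vapnik--Chervonenkis theory.

\begin{lem}\label{lem:env}
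Let $\eta:\R^d\to\R^n$ be linear and $q_\theta(y) = \prod_i p_i(y_i\mid\eta_i(\theta))$. For every nonempty $A\subseteq\R^d$ and measurable $E\subseteq\mathcal Y$,
\[
 \int_E\sup_{\theta\in A}q_\theta\,\dd\nu \leq n^C\sup_{\theta\in A}\int_E q_\theta\,\dd\nu + e^{-n^2/2},
\]
where $C$ depends only on $d$. The same holds if some $\eta_i$ are replaced by $\min(\eta_i,T)$ for a constant $T$.
\end{lem}

Put $W_i = 1\{Y_i>0\}$ and $F_i(t) = \pr(Y_i>0\mid\eta_i=t)$. For all three response types, $F_i$ is a distribution function with a positive, bounded, log-concave density.

\begin{defn}
A \emph{block system} consists of sets $B_1,\dots,B_m$ of observations, of size bounded uniformly in $n$, such that no level of any factor occurs in two sets. We write $g_{\theta,l}$ for the mass function of $W^{(l)} = (W_i)_{i\in B_l}$, and
\[
 \mathcal H(\theta) = \sum_{l=1}^m\Big(1-\sum_w\sqrt{g_{\theta,l}(w)g_{\theta^0,l}(w)}\Big)
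\]
for the sum of the squared Hellinger distances.
\end{defn}

\begin{thm}\label{thm:subset}
For every block system and every $A\subseteq\Theta$, bounded or not,
\[
 \pr\Big(\sup_{\theta\in A}L_n(\theta)\geq1\Big)\leq n^C\exp\Big\{-\inf_{\theta\in A}\mathcal H(\theta)\Big\}+\epsilon_n,
\]
where $C$ and the negligible sequence $\epsilon_n$ do not depend on $A$.
\end{thm}

\begin{proof}
Let $s = (1+\Vert\sigma\Vert^2)^{1/2}$, $t = (t_0,\dots,t_K) = (1,\sigma)/s$, and $\beta'=\beta/s$. With independent $\varepsilon_i\sim F_i$, we can realize the $W_i$ for all $\theta$ at once as
\[
 W_i(\theta) = 1\{x_i^\tsp\beta'+\zeta_i(t)\geq0\},\qquad \zeta_i(t) = \sum_{k=1}^K t_k\xi_{k,j_k(i)}-t_0\varepsilon_i .
\]
Since $\Vert t\Vert=1$, the density of $\zeta_i(t)$ is at most $C$. Partition $A$ into cells on which $t$ varies by at most $n^{-3}$ and each $x_i^\tsp\beta'$ either varies by at most $n^{-3}$, stays above $n$, or stays below $-n$. This takes polynomially many hyperplanes in the variables $(\beta',t)$, and so at most $n^C$ cells.

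Fix a cell $A'$ and a point $\theta'\in A'$. Except with negligible probability, $|\varepsilon_i|+\sum_k|\xi_{k,j_k(i)}|\leq n/2$. In that case $W_i(\cdot)$ can be non-constant on $A'$ only if $|x_i^\tsp\beta'+\zeta_i(t)|\leq 2n^{-2}$ at $\theta'$, which has probability $O(n^{-2})$. Therefore
\[
 \E_\xi\sup_{\theta\in A'}\pr_\theta(W^{(l)}=w_l\mid\xi)\leq g_{\theta',l}(w_l)+Cn^{-2}.
\]
For $w=(w_1,\dots,w_m)$, let $E_w$ be the set of $y\in\mathcal Y$ for which $W^{(l)}=w_l$ for all $l$. Apply Lemma \ref{lem:env} for fixed $\xi$ and use that the blocks involve disjoint parts of $\xi$. This gives
\[
 \int_{E_w}\sup_{A'}f_\theta\,\dd\nu\leq n^C\prod_l\{g_{\theta',l}(w_l)+Cn^{-2}\}+e^{-n^2/2}.
\]
By the Cauchy--Schwarz inequality on each $E_w$,
\begin{align*}
 \pr\Big(\sup_{A'}L_n\geq1,\ Y\in\mathcal Y\Big)&\leq\sum_w\int_{E_w}\Big(f_{\theta^0}\sup_{A'}f_\theta\Big)^{1/2}\dd\nu\\
 &\leq n^C\prod_l\Big(\sum_{w_l}\sqrt{g_{\theta',l}(w_l)g_{\theta^0,l}(w_l)}+C/n\Big)+2^ne^{-n^2/4}.
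\end{align*}
The product is at most $Ce^{-\mathcal H(\theta')}$ because $m\leq n$. Now sum over the cells.
\end{proof}

If $\mathcal H(\theta)\geq cm\min(1,\Vert\theta-\theta^0\Vert^2)$ and $m/\log n\to\infty$, the theorem gives the rate $(\log n/m)^{1/2}$ for global maximizers. It is suggested in \cite{EJ} that the full MLE should converge at least as fast as the slowest subset MLE. Under the general assumptions of that paper this is false, as the following example shows.

Take $m$ independent $\rN(\theta,1)$ variables, with $|\theta|\leq1$ and $\theta^0=0$, and put $\epsilon=(\log m/m)^{1/2}$. Add an independent observation $V$ on the circle $\R/\mathbb Z$. With probability $1/2$ it is uniform, and otherwise it equals $\theta/\epsilon+\zeta/m$, where $\zeta$ has a smooth density that is supported on $[-1,1]$ and positive at zero. The log-likelihood has a Lipschitz constant of polynomial order, so the assumptions of \cite{EJ} hold. On the event $V\in[1/4,3/4]$, which has probability $1/4$, the likelihood ratio is $O_\pr(1)$ uniformly for $|\theta|\leq\epsilon/5$, but equals $m^{1-V^2/2+o_\pr(1)}$ at $\theta=\epsilon V$. So the MLE errs by at least $\epsilon/5$ with probability at least $1/4-o(1)$. Removing the logarithm thus requires more information about the full likelihood.

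\section{Application to crossed mixed models}\label{sec:appl}

\subsection{Model and assumptions}

Let $K=2$. The levels of the two factors are called rows and columns. There are $N_1$ rows and $N_2\leq N_1$ columns, each observed at least once. We index all levels by $j$ and write $N(j)=N_k$ if $j$ belongs to factor $k$. Let $d_j$ be the number of observations at level $j$, and let $D_j=n/N(j)$ be its average over the factor.

Let $X$ have rows $x_i^\tsp$. Let the $i$th row of $Z$ have $+1$ at the row of observation $i$, $-1$ at its column, and zeros elsewhere. By symmetry of the normal law we may write $\eta=X\beta+ZU$, where $U\sim\rN(0,\Sigma)$ and $\Sigma=\diag(\sigma_1^2I_{N_1},\sigma_2^2I_{N_2})$. Define
\[
 M_\beta=X^\tsp(I_n+ZZ^\tsp)^{-1}X,\qquad M=\diag(M_\beta,N_1,N_2),\qquad\Vert h\Vert_M^2=h^\tsp Mh.
\]
Thus $M_\beta$ is the information for $\beta$ in the linear mixed model with unit variances, and
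\begin{equation}\label{eq:ridge}
 \delta^\tsp M_\beta\delta=\min\{\Vert r\Vert^2+\Vert b\Vert^2: X\delta=r+Zb\}.
\end{equation}

A \emph{row pair} is two observations in the same row and in different columns. A \emph{column pair} is defined symmetrically. In the following assumptions $a>0$ is a constant, which may be arbitrarily small.

\begin{assmp}\label{A:id}
$N_2\geq n^a$, and at least $aN_1$ rows contain a row pair. There is a block system with $m\geq aN_2$ in which every block contains a row pair and a column pair, and $\sum_l\sum_{i\in B_l}x_ix_i^\tsp\succeq amI_p$.
\end{assmp}

\begin{assmp}\label{A:gap}
There is $\kappa\leq n^{o(1)}$ such that $d_j\leq\kappa D_j$ for all $j$ and, for all $v\in\R^{N_1+N_2}$,
\[
 \min_{t\in\R}\sum_jD_j(v_j-t)^2\leq\kappa\Big\{\Vert Zv\Vert^2+\min_{t\in\R}\sum_j(v_j-t)^2\Big\}.
\]
\end{assmp}

\begin{assmp}\label{A:pred}
There is $\gamma$ with $1\leq\gamma\leq n^{-a}N_2^{1/2}$ such that, for every $\delta\in\R^p$, one can write $X\delta=r+Zb$ with
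\[
 \max_i nr_i^2\leq\gamma\,\delta^\tsp M_\beta\delta,\qquad\max_jN(j)b_j^2\leq\gamma\,\delta^\tsp M_\beta\delta .
\]
\end{assmp}

Assumption \ref{A:gap} holds in each of the following cases.
\begin{enumerate}
\item The table is full, with equally many observations in each cell. Taking $t$ on the left to be the mean of $v$ over the columns shows that $\kappa=1$ works.
\item $\max_jd_j\leq n^{o(1)}$, the design being otherwise arbitrary.
\item Every row has at most $n^{o(1)}$ observations, and the column counts are within a factor $n^{o(1)}$ of their average. To see this, sum $(v_{\rm col}-t)^2\leq2(v_{\rm col}-v_{\rm row})^2+2(v_{\rm row}-t)^2$ over the observations.
\item All $d_j$ are within a factor $n^{o(1)}$ of $D_j$, and the normalized Laplacian of the row--column graph has spectral gap at least $n^{-o(1)}$. This includes, with high probability, uniformly sampled tables with at least $C\log n$ observations per row on average \cite{CR}.
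\end{enumerate}

Assumption \ref{A:pred} is a Lindeberg-type condition: in view of \eqref{eq:ridge}, no observation or level should carry too large a share of the information. Lemma \ref{lem:info} below shows that Assumption \ref{A:id} implies $M_\beta\succeq cN_2I_p$. So Assumption \ref{A:pred} then holds automatically for an intercept-only model (take $r=0$), and for arbitrary predictors if $N_2\geq n^{2/3+\epsilon}$ for some $\epsilon>0$ (take $b=0$). For a full, equally replicated table, split $X\delta$ into a grand mean, row effects, column effects, and residuals. Then $\delta^\tsp M_\beta\delta$ has the order of $N_2(\text{mean})^2$ plus the sums of squares of the other three groups. It therefore suffices that in each group the largest square is at most $c\gamma$ times the average square.

\subsection{Subcollection selection and consistency}

One row pair and one column pair suffice to identify $\sigma$, whatever the predictors are. The next lemma makes this uniform over the unbounded set $\Theta$. It extends an argument of Jiang \cite[Section 4]{Jiang2013}, who treated the intercept-only logistic model with replicated cells.

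\begin{lem}\label{lem:id}
Under Assumption \ref{A:id}, $\mathcal H(\theta)\geq cN_2\min(1,\Vert\theta-\theta^0\Vert^2)$ for all $\theta\in\Theta$.
\end{lem}

\begin{thm}\label{thm:wald}
Under Assumption \ref{A:id} there is $C$ such that, with probability tending to one, $L_n$ attains its maximum over $\Theta$ and all maximizers lie in
\[
 \mathcal B_n=\{\theta:\Vert\theta-\theta^0\Vert\leq C(\log n/N_2)^{1/2}\}.
\]
\end{thm}

\begin{proof}
Apply Theorem \ref{thm:subset} to $A=\Theta\setminus\mathcal B_n$ with $C$ large, and use Lemma \ref{lem:id}. With probability tending to one, $\sup_AL_n<1=L_n(\theta^0)$. Finally, $L_n$ is continuous and $\mathcal B_n$ is compact.
\end{proof}

The proof also works when $\Theta$ is restricted by $\sigma_1=\sigma_2$. In the logit-normal model of \cite{EJ}, the eigenvalue condition assumed there gives Assumption \ref{A:id}, with the $2\times2$ squares along the diagonal as blocks (one of them $3\times3$ if the number of rows is odd). So under the hypotheses of \cite{EJ}, the global MLE in that model is consistent, with the rate above.

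\subsection{Asymptotic normality}

Let $\cI_n$ be the Fisher information of $Y$ at $\theta^0$. It has no closed form, but it is comparable to $M$.

\begin{lem}\label{lem:info}
Under Assumption \ref{A:id}, $cM\preceq\cI_n\preceq CM$ and $\cI_n\succeq cN_2I_d$. Moreover, if $\Vert\theta_n-\theta^0\Vert_M$ is bounded, then so is $\E[L_n(\theta_n)\log L_n(\theta_n)]$.
\end{lem}

To study the Hessian we modify the cumulant functions far from the origin. Let $T=(\log n)^{2/3}$. Let $\chi$ be smooth and odd, with $\chi(t)=t$ on $[-T,T]$, $0\leq\chi'\leq1$, and $|\chi|\leq T+1$. Let $\tilde\psi_i$ agree with $\psi_i$ on $[-T,T]$ and satisfy $\tilde\psi_i''=\psi_i''\circ\chi$. Then
\begin{equation}\label{eq:Lambda}
 \Lambda^{-1}\leq\tilde\psi_i''\leq\Lambda,\qquad|\tilde\psi_i'''|\leq\Lambda,\qquad\text{where }\Lambda=Ce^T=n^{o(1)}.
\end{equation}
Define $\tilde f_\theta$ by \eqref{eq:dens} with $\tilde\psi_i$ in place of $\psi_i$. Put $\tilde\ell(\theta;y)=\log\tilde f_\theta(y)-\sum_i\log k_i(y_i)$, which extends to a smooth function of all $y\in\R^n$. Fix a closed ball $\mathcal B$ centered at $\theta^0$ in the interior of $\Theta$.

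\begin{lem}\label{lem:trunc}
There are events $G_n$ with $\pr(G_n^c)$ negligible, on which
\[
 \max_{\alpha=0,1,2}\ \sup_{\theta\in\mathcal B}\Vert\nabla_\theta^\alpha(f_\theta-\tilde f_\theta)(Y)\Vert/f_{\theta^0}(Y)
\]
is bounded by a negligible sequence.
\end{lem}

The next lemma is the main estimate. We write $\partial_h$ for the derivative in $\theta$ in the direction $h$.

\begin{lem}\label{lem:deriv}
Under Assumptions \ref{A:id}--\ref{A:pred}, uniformly over $\theta\in\mathcal B$, $y\in\R^n$, and $\Vert h\Vert_M=1$,
\[
 \Vert\nabla_\theta\partial_h^2\tilde\ell(\theta;y)\Vert+n\Vert\nabla_y\partial_h^2\tilde\ell(\theta;y)\Vert_\infty\leq n^{o(1)}\gamma(1+\Vert y\Vert_\infty)^C.
\]
\end{lem}

The proof samples the random effects given $y$ by a Langevin diffusion and differentiates the sample path with respect to $\theta$. The derivatives solve heat equations with random conductances. This device comes from the Helffer--Sj\"ostrand representation for gradient interface models \cite{FS, HS, NS}.

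\begin{thm}\label{thm:main}
Suppose Assumptions \ref{A:id}--\ref{A:pred} hold, and let $\hat\theta_n$ maximize the likelihood over $\Theta$ whenever a maximizer exists. Then $cM\preceq\cI_n\preceq CM$, and
\[
 \cI_n^{1/2}(\hat\theta_n-\theta^0)=\cI_n^{-1/2}\nabla\ell(\theta^0;Y)+o_\pr(1)\ \overset{d}{\to}\ \rN(0,I_d).
\]
The model is locally asymptotically normal at $\theta^0$, so $\hat\theta_n$ is efficient. Moreover, $2\log L_n(\hat\theta_n)\overset{d}{\to}\chi^2_d$, and $-\cI_n^{-1/2}\nabla^2\ell(\hat\theta_n;Y)\cI_n^{-1/2}\to I_d$ in probability.
\end{thm}

\begin{proof}
\emph{The Hessian at $\theta^0$.} Fix $h=h_n$ with $\Vert h\Vert_M=1$, and put $J=\partial_h^2\tilde\ell(\theta^0;Y)$. Generate each $Y_i$ from its two random effects and an independent uniform variable. Resampling $U_j$ changes at most $d_j$ responses, and resampling a uniform variable changes at most one. The Efron--Stein inequality \cite{ES} bounds $\var(J)$ by half the sum of the mean squared changes in $J$. Since $\sum_jd_j^2\leq2n\max_jd_j\leq2\kappa n^2/N_2$, Lemma \ref{lem:deriv} gives
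\[
 \var(J)\leq n^{o(1)}(\gamma/n)^2\Big(\sum_jd_j^2+n\Big)\leq n^{o(1)}\gamma^2/N_2\to0 .
\]
At $\theta^0$, the ratios $\nabla f/f$ and $\nabla^2f/f$ are conditional expectations, given $Y$, of the same ratios for the density of $(Y,\xi)$. Hence their moments are of polynomial order, and $\E\nabla^2\ell=-\cI_n$. Lemma \ref{lem:trunc} then shows that $\nabla\tilde\ell-\nabla\ell\to0$ in probability at $\theta^0$, and that $\E(J;G_n)=-h^\tsp\cI_nh+o(1)$. Also $|\E(J;G_n)-\pr(G_n)\E J|\leq\var(J)^{1/2}$. Since $h^\tsp\cI_nh$ is bounded, we get $J=-h^\tsp\cI_nh+o_\pr(1)$.

\emph{The Hessian on $\mathcal B_n$.} By Lemma \ref{lem:deriv}, $\partial_h^2\tilde\ell(\cdot\,;Y)$ varies over $\mathcal B_n$ by at most
\[
 n^{o(1)}\gamma(\log n/N_2)^{1/2}(1+\Vert Y\Vert_\infty)^C=o_\pr(1).
\]
Finitely many directions determine a symmetric matrix, so Lemma \ref{lem:info} yields
\begin{equation}\label{eq:hess}
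 \sup_{\theta\in\mathcal B_n}\big\Vert\cI_n^{-1/2}\nabla^2\tilde\ell(\theta;Y)\cI_n^{-1/2}+I_d\big\Vert=o_\pr(1).
\end{equation}
Let $\Delta_n=\cI_n^{-1/2}\nabla\ell(\theta^0;Y)$, which has identity covariance matrix. Taylor's formula and Lemma \ref{lem:trunc} give, uniformly over $\theta=\theta^0+\cI_n^{-1/2}u\in\mathcal B_n$,
\begin{equation}\label{eq:lan}
 L_n(\theta)=\exp\big\{u^\tsp\Delta_n-\Vert u\Vert^2/2+o_\pr(1)(1+\Vert u\Vert^2)\big\}+o_\pr(1).
\end{equation}
Since $\cI_n\succeq cN_2I_d$, the range of $u$ eventually contains every bounded set.

\emph{The score.} We use a classical argument \cite{LeCam, Sweeting}. For fixed $u$, the left side of \eqref{eq:lan} has mean one and is uniformly integrable by Lemma \ref{lem:info}. So every subsequential limit $\Delta$ of $\Delta_n$ satisfies $\E e^{u^\tsp\Delta}=e^{\Vert u\Vert^2/2}$ for all $u$. Thus $\Delta_n\overset{d}{\to}\rN(0,I_d)$, and \eqref{eq:lan} is local asymptotic normality.

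\emph{The estimator.} By Theorem \ref{thm:wald}, $\hat\theta_n\in\mathcal B_n$ with probability tending to one. Put $\hat u=\cI_n^{1/2}(\hat\theta_n-\theta^0)$, and compare \eqref{eq:lan} at $\hat u$ and at $u=\Delta_n$. This gives $\Vert\hat u-\Delta_n\Vert^2\leq o_\pr(1)(1+\Vert\hat u\Vert^2)$. Hence $\hat u=\Delta_n+o_\pr(1)$ and $2\log L_n(\hat\theta_n)=\Vert\Delta_n\Vert^2+o_\pr(1)$. Finally, at $\hat\theta_n$ we have $f\geq f_{\theta^0}$ and $\nabla f=0$. So on $G_n$, $\nabla^2\ell$ equals $\nabla^2\tilde\ell$ there up to negligible relative and additive errors, and the last claim follows from \eqref{eq:hess}.
\end{proof}

Thus $\hat\sigma_k$ converges at the exact rate $N_k^{-1/2}$, and every linear function of $\hat\beta$ converges at the rate it would have in the linear mixed model with the same design. The proof applies unchanged to the submodel $\sigma_1=\sigma_2$, with the information of that submodel. In an $N\times N$ table with a bounded number of observations per cell, the rate $n^{-1/4}$ conjectured in \cite{EJ} is therefore correct for the variance components. Coefficients of predictors whose residuals, as defined after Assumption \ref{A:pred}, have a nondegenerate covariance matrix converge at the faster rate $n^{-1/2}$. In the simplest case the limit is explicit.

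\begin{cor}\label{cor:full}
Suppose the table is full with one observation per cell, $x_i^\tsp\beta=\mu$, and $N_2\geq n^a$. Then
\[
 \frac{\hat\mu-\mu}{(\sigma_1^2/N_1+\sigma_2^2/N_2)^{1/2}},\qquad\sqrt{2N_1}\,\frac{\hat\sigma_1-\sigma_1}{\sigma_1},\qquad\sqrt{2N_2}\,\frac{\hat\sigma_2-\sigma_2}{\sigma_2},
\]
with the parameters at their true values, are asymptotically independent standard normal.
\end{cor}

The proof is at the end of the Appendix.

\section{Discussion}\label{sec:disc}

Theorem \ref{thm:main} justifies Wald and likelihood ratio inference for the exact MLE, including in designs where the random effects cannot be estimated consistently. It does not cover maximizers of a Laplace approximation.

The result falls short of asymptotic normality for every crossed design. Theorem \ref{thm:subset} allows any number of factors, but the maximum principle behind Lemma \ref{lem:deriv} is specific to two. For two factors, Theorem \ref{thm:wald} and Lemma \ref{lem:info} do not use Assumptions \ref{A:gap} and \ref{A:pred}. We do not know whether normality can fail in poorly connected designs with polynomially many observations per level. We have also not treated subpolynomial $N_2$, variance components on the boundary, unknown dispersion, or the autoregressive linear model of \cite{EJ}.

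\appendix
\section{Proofs}

\begin{proof}[Proof of Lemma \ref{lem:env}]
Let $J_i=[-n^2,3\log n]$ for a Poisson response and $J_i=[-n^2,n^2]$ otherwise, and let $|y|\leq n$. On each half-line outside $J_i$, either $p_i(y\mid t)\leq e^{-n^2}$ throughout or $p_i(y\mid t)\geq1-e^{-n^2}$ throughout. On $J_i$ we have $|\partial_t\log p_i|\leq2n^3$. Cut $J_i$ into intervals of length at most $n^{-4}/4$. Since $p_i\leq1$, for $t,t'$ in the same interval or half-line,
\[
 p_i(y\mid t)\leq(1+1/n)p_i(y\mid t')+e^{-n^2}.
\]
This remains true with $\min(t,T)$ and $\min(t',T)$ in place of $t$ and $t'$.

The cut points define polynomially many hyperplanes in $\R^d$. These divide $\R^d$ into at most $n^C$ classes, on each of which every $\eta_i$ stays in one interval or half-line. Choose a point $\theta'\in A$ from each class that meets $A$. Multiplying over $i$ gives $\sup_Aq_\theta\leq e\sum_{\theta'}q_{\theta'}+3ne^{-n^2}$ on $\mathcal Y$. Integrate over $E$ and use $\nu(\mathcal Y)\leq(2n+1)^n$.
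\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:id}]
Consider two observations, labeled 1 and 2, with linear predictors $a_k+sG_k$. Here $(G_1,G_2)$ is standard bivariate normal with correlation $\varrho\in[0,1]$. Fix the success probabilities $\pi_k\in(0,1)$ of $W_1,W_2$. This determines $a_k=a_k(s)$. Put
\[
 \varphi_k(g)=F_k(a_k(s)+sg),\qquad q(s,\varrho)=\E[\varphi_1(G_1)\varphi_2(G_2)].
\]
As $s\to\infty$, $\varphi_k$ tends almost everywhere to the indicator of a half-line of normal measure $\pi_k$. So $q$ extends continuously, jointly with $(\pi_1,\pi_2)$, to $(s,\varrho)\in[0,\infty]\times[0,1]$. We claim that for $0<s<\infty$,
\begin{equation}\label{eq:mono}
 \partial_\varrho q>0\quad(0<\varrho<1),\qquad\partial_sq>0\quad(0<\varrho\leq1).
\end{equation}
The first derivative equals $\E[\varphi_1'(G_1)\varphi_2'(G_2)]$, by Gaussian integration by parts. For the second, $\partial_s\varphi_1(g)=F_1'(a_1+sg)(a_1'(s)+g)$ has normal mean zero and changes sign once, from negative to positive. The function $\E[\varphi_2(G_2)\mid G_1=g]$ is strictly increasing. Subtracting its value at the sign change shows that $\E[\partial_s\varphi_1(G_1)\varphi_2(G_2)]>0$. The other term is symmetric.

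Now fix a block and treat $a_i=x_i^\tsp\beta$, $i\in B_l$, as free parameters. Put $s=\Vert\sigma\Vert$ and $\varrho=\sigma_1^2/s^2$, chosen arbitrarily if $s=0$. Let $\Psi(a,\sigma)$ list the success probabilities of the $W_i$ and the joint success probabilities of the row pair and the column pair. The last two have the form $q_1(s,\varrho)$ and $q_2(s,1-\varrho)$.

For fixed marginal probabilities, \eqref{eq:mono} shows that the Jacobian matrix of these two in $(s,\varrho)$ has rows with signs $(+,+)$ and $(+,-)$. Hence $\Psi$ has a nonsingular Jacobian at the true value. Also by \eqref{eq:mono}, no other $(s,\varrho)\in[0,\infty]\times[0,1]$ gives the true values of both $q_1$ and $q_2$. Indeed, $q_1$ differs if $s$ and $\varrho$ move weakly in the same direction, and $q_2$ differs otherwise. By compactness, convergence of $\Psi$ to its true value forces convergence of $(s,\varrho)$, and then of $a$.

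The true values $a^0$ range over a compact set, and there are finitely many types of blocks. So these two facts give, with a common $c$,
\[
 \Vert\Psi(a,\sigma)-\Psi(a^0,\sigma^0)\Vert^2\geq c\min\Big\{1,\Vert\sigma-\sigma^0\Vert^2+\sum_{i\in B_l}(x_i^\tsp\delta)^2\Big\},\qquad\delta=\beta-\beta^0.
\]
The left side is at most $C$ times the squared Hellinger distance of the block. If $\Vert\theta-\theta^0\Vert>1$, shrinking $\theta-\theta^0$ to unit length can only decrease the right side. After this shrinking the second argument of the minimum is bounded, so the minimum can be dropped at the cost of a constant. Summing over $l$ and using Assumption \ref{A:id} finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:info}]
We drop the superscript on $\theta^0$. Write $h=(\delta,\delta_1,\delta_2)$ and $\cI(h)=h^\tsp\cI_nh$. Put $w_i=\psi_i''(\eta_i)$ and $\Omega=\diag(w_i)$. All moments of $w_i$ and $1/w_i$ are bounded. Lower bounds come from subsets of the data, and upper bounds from augmenting the data.

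\emph{Upper bounds.} Let $X\delta=r+Zb$. Under $\theta+th$, the vector $V=U+tb$ is normal with mean $tb$, and $\eta=X\beta+tr+ZV$. The score of $(Y,V)$ at $t=0$ is
\begin{equation}\label{eq:score}
 S_h=r^\tsp\{Y-\psi'(\eta)\}+b^\tsp\Sigma^{-1}U+\sum_{k=1}^2\delta_k\big(\Vert U^{(k)}\Vert^2/\sigma_k^3-N_k/\sigma_k\big),
\end{equation}
where $U^{(k)}$ holds the effects of factor $k$. We have $\partial_h\ell=\E(S_h\mid Y)$. With the minimizing $r,b$ from \eqref{eq:ridge}, $\cI(h)\leq\E S_h^2\leq C\Vert h\Vert_M^2$.

The information in $Y$ is at least that in the blocks, which equals $\lim_{t\to0}8t^{-2}\mathcal H(\theta+th)$. So Lemma \ref{lem:id} gives
\begin{equation}\label{eq:low1}
 \cI(h)\geq cN_2\Vert h\Vert^2.
\end{equation}
In particular, $\Vert h\Vert\to0$ if $\Vert h\Vert_M$ is bounded. In that case the Kullback--Leibler divergence of the law of $(Y,V)$ at $t=1$ from that at $t=0$ is at most $C(\Vert r\Vert^2+\Vert b\Vert^2+\sum_kN_k\delta_k^2)$. Here we used $\psi_i''(t+u)\leq e^{|u|}\psi_i''(t)$ and $|r_i|\leq\Vert r\Vert\leq C$. The divergence for $Y$ alone is no larger, which proves the last claim of the lemma.

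\emph{Lower bound for $\beta$.} The Brascamp--Lieb inequality \cite[Theorem 4.1]{BL} states that $\var(F)\leq\E[\nabla F^\tsp(\nabla^2\Phi)^{-1}\nabla F]$ under a density proportional to $e^{-\Phi}$ with $\nabla^2\Phi\succ0$. For $U$ given $Y$ we have $\nabla^2\Phi=H:=\Sigma^{-1}+Z^\tsp\Omega Z$. By the Cauchy--Schwarz inequality it follows that
\begin{equation}\label{eq:BL}
 \nabla_UF=Z^\tsp\phi+e\quad\Longrightarrow\quad\E\var(F\mid Y)\leq\E\Big(\sum_i\phi_i^2/w_i+e^\tsp\Sigma e\Big).
\end{equation}
For $h=(\delta,0,0)$, use \eqref{eq:score} with $r=X\delta$ and $b=0$, so that $\nabla_US_h=-Z^\tsp\Omega r$. The Brascamp--Lieb inequality, Woodbury's formula, and convexity of matrix inversion give
\begin{align}
 \cI(\delta,0,0)&=\E S_h^2-\E\var(S_h\mid Y)\geq\E\,r^\tsp(\Omega-\Omega ZH^{-1}Z^\tsp\Omega)r\notag\\
 &=\E\,r^\tsp(\Omega^{-1}+Z\Sigma Z^\tsp)^{-1}r\geq r^\tsp(\E\Omega^{-1}+Z\Sigma Z^\tsp)^{-1}r\geq c\,\delta^\tsp M_\beta\delta.\label{eq:low2}
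\end{align}
Since $\cI(\cdot)^{1/2}$ is a norm, \eqref{eq:low1}, \eqref{eq:low2}, and the upper bound imply
\[
 \Vert h\Vert_M\leq C\cI(h)^{1/2}+CN_1^{1/2}|\delta_1|.
\]
We show below that
\begin{equation}\label{eq:low3}
 N_1^{1/2}|\delta_1|\leq C\cI(h)^{1/2}+C(N_2/N_1)^{1/2}\Vert h\Vert_M.
\end{equation}
This gives $\cI_n\succeq cM$ when $N_1/N_2$ exceeds a large constant. Otherwise \eqref{eq:low1} bounds $N_1^{1/2}|\delta_1|$ and gives the same conclusion.

\emph{Proof of \eqref{eq:low3}.} Select a row pair in each of at least $aN_1$ rows, and condition on the column effects. A selected pair, labeled 1 and 2, has linear predictors $a_k+\sigma_1G$ with $G$ standard normal. Let $\pi_1,\pi_2,q$ be the marginal and joint success probabilities of $W_1,W_2$, as functions of $(a_1,a_2)$. Put $\alpha_k=\partial_{a_k}q/\partial_{a_k}\pi_k\in(0,1)$ and
\[
 R_{\rm row}=W_1W_2-q-\alpha_1(W_1-\pi_1)-\alpha_2(W_2-\pi_2),\qquad R=\sum R_{\rm row}.
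\]
The terms are bounded, and conditionally independent and centered. Hence $\E R^2\leq CN_1$.

Take $S_h$ with the minimizing $r,b$. Then $\E(RS_h)$ is the derivative at $t=0$ of the mean of $R$, viewed as a fixed function of $Y$ and the column part of $V$. The change in the law of that column part contributes nothing, because $R$ is conditionally centered. Shifts of $a_1,a_2$ contribute nothing, by the choice of $\alpha_k$. What remains for each pair is $\delta_1\E[\partial_sq(\sigma_1,1)]$, in the notation of \eqref{eq:mono}. The integrand is positive and continuous in $(a_1,a_2)$, and these variables are tight. So $|\E(RS_h)|\geq cN_1|\delta_1|$. Since $\E(RS_h)=\E(R\,\partial_h\ell)+\E\cov(R,S_h\mid Y)$,
\[
 cN_1|\delta_1|\leq CN_1^{1/2}\cI(h)^{1/2}+C\{\E\var(R\mid Y)\}^{1/2}\Vert h\Vert_M .
\]
It remains to show that $\E\var(R\mid Y)\leq CN_2$.

We have $\partial_{a_k}R_{\rm row}=-\sum_{l=1}^2(\partial_{a_k}\alpha_l)(W_l-\pi_l)$, and the derivatives of $\alpha_l$ are bounded. Indeed, $\alpha_1$ is the mean of $F_2(a_2-a_1+z)$ under the density proportional to $F_1'(z)\exp\{-(z-a_1)^2/(2\sigma_1^2)\}$. Its derivatives involve only the mean of $F_2'$ and $\cov(F_2,z)/\sigma_1^2$, and $\var(z)\leq\sigma_1^2$ by log-concavity of $F_1'$ and the Brascamp--Lieb inequality. The case of $\alpha_2$ is symmetric.

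Let $g=\nabla_UR$, which vanishes on rows, and let $d_j'$ count the selected observations in column $j$. Then $g_j$ is a sum of $d_j'$ bounded terms that are conditionally independent and centered, so $\E g_j^4\leq C(d_j')^2$. Put $\phi_i=-g_j/d_j'$ for selected observations $i$ in column $j$, and $\phi_i=0$ otherwise. Then $e=g-Z^\tsp\phi$ vanishes on columns. Each row has at most two selected observations, so $\Vert e\Vert^2\leq2\Vert\phi\Vert^2$. Also $\E[\phi_i^2(1+1/w_i)]\leq C/d_j'$, by the Cauchy--Schwarz inequality. Thus \eqref{eq:BL} gives the bound $CN_2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:trunc}]
Let $\mathcal Y'=\{y:\Vert y\Vert_\infty\leq e^T\}\subseteq\mathcal Y$. For a large constant $C_0$, the event $\mathcal E=\{\Vert\xi\Vert_\infty\leq T/C_0\}$ implies $|\eta_i|\leq T/2$ for all $i$ and all $\theta\in\mathcal B$. Since $T^2/\log n\to\infty$, $\pr(\mathcal E^c)$ is negligible. By Chernoff's bound, so is $\pr(Y\notin\mathcal Y')$. On $\mathcal E$ the integrands defining $f_\theta$ and $\tilde f_\theta$ agree.

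Let $\tilde p_i$ be $p_i$ with $\tilde\psi_i$ in place of $\psi_i$. We have $\tilde\psi_i\geq\psi_i$, and so $\tilde p_i\leq p_i$, except for Poisson responses at $t>T$. In that case $\tilde\psi_i'(t)\geq e^T\geq y_i$ on $\mathcal Y'$, so $\tilde p_i(y_i\mid t)\leq p_i(y_i\mid T)$. Differentiating either integrand at most twice in $\theta\in\mathcal B$ multiplies it by a factor of size at most $n^Ce^{C\Vert\xi\Vert_\infty}$ on $\mathcal Y'$. Both forms of Lemma \ref{lem:env}, applied for fixed $\xi$, therefore give
\[
 \int_{\mathcal Y'}\sup_{\theta\in\mathcal B}\Vert\nabla_\theta^\alpha(f_\theta-\tilde f_\theta)\Vert\,\dd\nu\leq n^C\,\E\big(e^{C\Vert\xi\Vert_\infty};\mathcal E^c\big),\qquad\alpha=0,1,2.
\]
The right side is negligible, by the Cauchy--Schwarz inequality and $\E e^{2C\Vert\xi\Vert_\infty}\leq C'n$. The left side is the mean of the ratio in the lemma on $\{Y\in\mathcal Y'\}$. Markov's inequality completes the proof.
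\end{proof}

For the proof of Lemma \ref{lem:deriv} we need a stability estimate. Let $\osc(v)=\max_jv_j-\min_jv_j$ and $D=\diag(D_j)$. Let $\tau_j=1/\Sigma_{jj}$ and
\[
 Q=\diag(\tau)-\tau\tau^\tsp\Big/\sum_j\tau_j,\qquad\text{so that}\qquad v^\tsp Qv=\min_{t\in\R}\sum_j\tau_j(v_j-t)^2.
\]

\begin{lem}\label{lem:heat}
Suppose Assumption \ref{A:gap} holds and all $\tau_j\in[c,C]$. Let $H(s)=Q+Z^\tsp\Omega(s)Z$, where $\Omega(s)$ is diagonal, possibly random, with entries in $[\Lambda^{-1},\Lambda]$. If $Du'(s)=-H(s)u(s)+g(s)$ and $u(0)=0$, then for every $q\geq1$,
\[
 \sup_{s\geq0}\Vert\osc u(s)\Vert_{L^q}\leq n^{o(1)}\sup_{s\geq0}\big\Vert\,\Vert D^{-1}g(s)\Vert_\infty\big\Vert_{L^q}.
\]
\end{lem}

\begin{proof}
First let $u$ solve the equation with $g=0$ from some time $s_0$. The matrix $-D^{-1}H(s)$ has nonnegative off-diagonal entries and zero row sums. So it generates a Markov chain, and $\osc u$ is nonincreasing.

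Put $\mathcal V(u)=\min_t\sum_jD_j(u_j-t)^2$. By Assumption \ref{A:gap},
\[
 \tfrac{\dd}{\dd s}\mathcal V(u)=-2u^\tsp Hu\leq-2\lambda\mathcal V(u),\qquad\lambda=c/(\kappa\Lambda).
\]
Since $D_j\geq1$ and $\sum_jD_j=2n$, we have $\osc(u)^2/2\leq\mathcal V(u)\leq n\osc(u)^2/2$. Therefore
\[
 \osc u(s_0+s)\leq\min(1,n^{1/2}e^{-\lambda s})\osc u(s_0).
\]
This deterministic kernel has integral at most $(1+\log n)/\lambda=n^{o(1)}$. The claim follows from Duhamel's formula and Minkowski's inequality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:deriv}]
Fix $\theta$, $y$, and $h=(\delta,\delta_1,\delta_2)$ with $\Vert h\Vert_M=1$. Then $|\delta_k|\leq N_k^{-1/2}$. By Assumption \ref{A:pred}, $X\delta=r+Zb$ with $|r_i|\leq(\gamma/n)^{1/2}$ and $|b_j|\leq\{\gamma/N(j)\}^{1/2}$. We work along $\theta+th$, for $t$ so small that $\Vert tr\Vert_\infty\leq1$, $\Vert tb\Vert_\infty\leq1$, and the $\sigma_k$ stay bounded away from zero. Now $\tau$ and $Q=Q_t$ depend on $t$. We write $A\lesssim B$ if, for each $q$,
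\[
 \Vert A\Vert_{L^q}\leq n^{o(1)}(1+\Vert y\Vert_\infty)^CB,
\]
uniformly in all indices, in $t$, and in the time $s$ introduced below.

\emph{Step 1: first derivatives of $\tilde\ell$.} Let $\tilde\E$ denote expectation over $U$ given $y$ in the modified model at $\theta+th$. Put $v=U+tb$, so that $\eta=X\beta+tr+Zv$, and define
\[
 e_j(t,v)=v_j-tb_j-\sum_l\pi_l(v_l-tb_l),\qquad\pi_l=\tau_l\Big/\sum_j\tau_j.
\]
Adding a constant to $U$ does not change $ZU$. So under $\tilde\E$, the weighted mean $\sum_l\pi_lU_l$ is $\rN(0,1/\sum_j\tau_j)$ and independent of $e$. Modulo constants, $v$ has density proportional to $e^{-\Phi_t}$, where
\[
 \Phi_t(v)=\tfrac12(v-tb)^\tsp Q_t(v-tb)+\sum_i\{\tilde\psi_i(\eta_i)-y_i\eta_i\}.
\]
Differentiation under the integral sign gives
\begin{equation}\label{eq:first}
\begin{gathered}
 \partial_{y_i}\tilde\ell=\tilde\E\eta_i,\qquad\nabla_\beta\tilde\ell=\sum_ix_i\{y_i-\tilde\E\tilde\psi_i'(\eta_i)\},\\
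 \partial_{\sigma_k}\tilde\ell=\sigma_k^{-3}\Big(\tilde\E\sum_{j\text{ in factor }k}e_j^2+N_k\Big/\sum_j\tau_j\Big)-N_k/\sigma_k.
\end{gathered}
\end{equation}
We must bound the second $t$-derivatives of these expressions.

\emph{Step 2: the Gaussian part.} Let $G(t,v)=Q_t(v-tb)$, so that $G_j=\tau_je_j$. For $\alpha=0,1,2$, direct differentiation gives $|\partial_t^\alpha\tau_j|\leq CN(j)^{-\alpha/2}$ and $|\partial_t^\alpha\pi_l|\leq CN_1^{-1}N(l)^{-\alpha/2}$. Moreover, $\sum_lN_1^{-1}N(l)^{-\alpha/2}\leq2N_1^{-\alpha/2}$. Hence, for fixed vectors $v$ and $u$,
\begin{equation}\label{eq:prior}
\begin{aligned}
 |\partial_t^\alpha e_j|+|\partial_t^\alpha G_j|&\leq C(\osc v+\gamma^{1/2})N(j)^{-\alpha/2},&&\alpha=1,2,\\
 |\partial_t^\alpha(\nabla_ve_j)^\tsp u|+|\partial_t^\alpha(Q_tu)_j|&\leq C\osc(u)N(j)^{-\alpha/2},&&\alpha=0,1.
\end{aligned}
\end{equation}

\emph{Step 3: a diffusion.} With one standard Brownian motion $B$ for all $t$, let $v(s)$ solve
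\[
 D\,\dd v=-\big[G(t,v)+Z^\tsp\{\tilde\psi'(\eta)-y\}\big]\dd s+(2D)^{1/2}\dd B,\qquad v(0)=0.
\]
This is a Langevin equation for $\Phi_t$. Its drift is smooth and globally Lipschitz, and $\Phi_t$ is strongly convex modulo constants. So modulo constants, the law of $v(s)$ converges with all moments to the law in Step 1 as $s\to\infty$. The noise is additive, so each path is twice differentiable in $t$.

We first show that $\osc v(s)\lesssim1$. Let $\Xi$ solve the same equation without the $Z^\tsp$ term. Then $\Xi_j-\Xi_l$ is normal, with mean at most $2\osc(tb)$ in absolute value and variance at most the stationary value $\Sigma_{jj}+\Sigma_{ll}$. Thus $\osc\Xi\lesssim1$. By the mean value theorem and \eqref{eq:Lambda}, $v-\Xi$ solves the equation in Lemma \ref{lem:heat} with
\[
 g=-Z^\tsp\{\tilde\psi'(X\beta+tr+Z\Xi)-y\}.
\]
Assumption \ref{A:gap} gives $\Vert D^{-1}Z^\tsp\phi\Vert_\infty\leq\kappa\Vert\phi\Vert_\infty$ for every $\phi$. So Lemma \ref{lem:heat} yields $\osc v\lesssim1$.

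\emph{Step 4: derivatives of the path.} Let dots denote total derivatives in $t$, so that $\dot\eta=r+Z\dot v$ and $\ddot\eta=Z\ddot v$. Put $\Omega(s)=\diag\{\tilde\psi_i''(\eta_i)\}$. Then $\dot v$ and $\ddot v$ solve the equation in Lemma \ref{lem:heat}, with respective forcing terms
\[
 g^{(1)}=-\partial_tG-Z^\tsp\Omega r,\qquad g^{(2)}=-\partial_t^2G-2(\partial_tQ_t)\dot v-Z^\tsp\big(\tilde\psi_i'''(\eta_i)\dot\eta_i^2\big)_{i\leq n}.
\]
Recall that $D_j=n/N(j)$ and $N(j)\leq n$. By \eqref{eq:Lambda} and \eqref{eq:prior}, $\Vert D^{-1}g^{(1)}\Vert_\infty\lesssim(\gamma/n)^{1/2}$. Lemma \ref{lem:heat} gives
\[
 \osc\dot v+\Vert\dot\eta\Vert_\infty\lesssim(\gamma/n)^{1/2}.
\]
Inserting this in $g^{(2)}$ gives $\Vert D^{-1}g^{(2)}\Vert_\infty\lesssim\gamma/n$, and hence
\[
 \osc\ddot v+\Vert\ddot\eta\Vert_\infty\lesssim\gamma/n.
\]
By \eqref{eq:prior} and the chain rule, $e_j\lesssim1$, $\dot e_j\lesssim\{\gamma/N(j)\}^{1/2}$, and $\ddot e_j\lesssim\gamma/N(j)$.

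\emph{Step 5: conclusion.} In \eqref{eq:first}, replace $\tilde\E$ by the expectation at time $s$. By Step 4, the second $t$-derivatives of $\eta_i$ and of $\tilde\psi_i'(\eta_i)$ are $\lesssim\gamma/n$. That of $\sigma_k^{-3}\sum_{j\text{ in factor }k}e_j^2$ is $\lesssim\gamma$. The deterministic terms have second derivatives of order $O(1)$, because $N_k\delta_k^2\leq1$. So the second derivative of the first expression in \eqref{eq:first} is $\lesssim\gamma/n$, and those of the other two are $\lesssim\gamma$.

These bounds are uniform in $s$ and in $t$ near zero. They therefore hold for second difference quotients in $t$, and survive the limit $s\to\infty$. Since $\tilde\ell$ is smooth, letting the step size tend to zero proves the lemma.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:full}]
Assumptions \ref{A:id}--\ref{A:pred} hold, possibly with a smaller $a$, by the remarks in Section \ref{sec:appl}. Put $\rho=\sigma_1^2/N_1+\sigma_2^2/N_2$. For the intercept, use \eqref{eq:score} with $r=0$, $b_j=\sigma_1^2/(N_1\rho)$ on rows, and $b_j=-\sigma_2^2/(N_2\rho)$ on columns. The scores \eqref{eq:score} for $\mu,\sigma_1,\sigma_2$ are then uncorrelated, with variances $1/\rho$, $2N_1/\sigma_1^2$, and $2N_2/\sigma_2^2$. By Theorem \ref{thm:main}, it suffices to show that their expected conditional variances given $Y$ are of smaller order. We use \eqref{eq:BL}.

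For $\mu$, the gradient is $Z^\tsp\phi$ with $\phi_i=1/(n\rho)$. This gives the bound $C/(n\rho^2)=o(1/\rho)$.

For $\sigma_1$, the gradient is a constant multiple of $(U^{(1)},0)$. Let $\bar U$ be the mean of the row effects. Take $\phi_i=(U_j-\bar U)/N_2$ for observations $i$ in row $j$. Then $e=(U^{(1)},0)-Z^\tsp\phi$ equals $\bar U$ on rows and zero on columns. This gives the bound $C(N_1/N_2+1)=o(N_1)$. The case of $\sigma_2$ is symmetric.
\end{proof}

\end{document}
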